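\documentclass{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\mO}{\mathcal{O}}
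\newcommand{\mM}{\mathcal{M}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\MW}{{}^{M}W}
\newcommand{\tl}{\tilde{\lambda}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Inv}{\mathrm{Inv}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Fontaine operators on arbitrary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the geometric Fontaine operator of an arbitrary Shimura variety, in regular and singular weights. This extends Jiang's computation for Hilbert modular varieties. The plectic structure found there is a case of a faithful action of the cohomology ring of a flag variety, in which the Fontaine operator is the Lefschetz class. Pan's identity $N=d\circ\bar d$ holds along every edge of the Bruhat order.

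As applications, we prove a classicality theorem at the level of sheaves, and we show that the Fontaine operator on the completed cohomology of an $n$-dimensional Shimura variety satisfies $\theta^{n+1}=0$ on every eigenspace of the centre of the enveloping algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Fontaine operator is the nilpotent operator that measures the failure of a $p$-adic Galois representation with integral Sen weights to be de Rham \cite{Fon}. Pan \cite{Pan} showed that on modular curves it is a product $d\circ\bar d$ of two differential operators. Jiang \cite{JVin} used Vinberg semigroups to build a local model for the de Rham period sheaf of any Shimura variety, and computed the operator on this model for $\GL_2$ and $\mathrm{Res}_{F/\QQ}\GL_2$ in regular weight. That computation, \cite[Theorem 1.3]{JVin}, is the result from which the classicality and modularity theorems of \cite{JVin} are deduced.

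Here we treat all groups. We will
\begin{enumerate}
\item extend \cite[Theorem 1.3]{JVin} to all Shimura data and to singular weights, with exact constants;
\item show that a subsheaf cut out by an ideal of the enveloping algebra is de Rham exactly when the ideal forces local algebraicity;
\item bound the nilpotency order of the Fontaine operator on completed cohomology.
\end{enumerate}

Fix a Shimura datum of dimension $n$, a tame level $K^p$, and a large finite extension $L/\QQ_p$. Let $G$ be the split reductive group over $L$ called $G^c$ in \cite{JVin}. Put $\fg=\mathrm{Lie}\,G$ and $U=U(\fg)$, with centre $Z$. Choose $T\subset B\subset G$ so that the Hodge cocharacter $\mu$ is dominant. Let $M$ be the centralizer of $\mu$, and let $Z_M$ be the centre of $U(\fm)$. Let $\MW$ be the set of minimal length representatives of $W_M\backslash W$, with the Bruhat order.

Let $|\mX|$ be the topological space of the toroidal compactification at infinite level. We write $\BB^+$ for the locally analytic period sheaf $\BB^{+,\la}_{\mathrm{dif},K^p,L}$ of \cite{JVin} on $|\mX|$, and put
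\[
\mO^{\la}=\BB^+/t,\qquad \BB_{a,b}=t^a\BB^+/t^b\BB^+ .
\]
These sheaves carry an action of $U$ and of the generator $\theta$ of $\mathrm{Lie}\,\mathrm{Gal}(L_\infty/L)$ with $\theta t=t$, where $L_\infty=L(\zeta_{p^\infty})$.

A weight $\lambda\in\ft^*$ defines the character by which $Z$ acts in highest weight $\lambda-\rho$. We always take $\lambda$ antidominant in its $W$-orbit. The Sen weights allowed by $\lambda$ are the numbers $k_w=\langle\rho-w\lambda,\mu\rangle$ for $w\in\MW$. We call $\lambda$ \emph{$\mu$-integral} if they are all integers. Our object of study is
\[
\sD_\lambda:=E_0^\theta\, R\!\Hom_Z(\lambda,\BB_{a,b}),\qquad a\ll0\ll b,
\]
where $E_0^\theta$ is the generalized kernel of $\theta$. The action of $\theta$ on $\sD_\lambda$ is the \emph{geometric Fontaine operator}.

The answer has two ingredients. The first is the graded ring
\[
\bar C:=S^{W_M}/(S^W_+),\qquad S=\Sym\ft .
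\]
It is the cohomology ring of the $n$-dimensional flag variety of the dual group attached to $\mu$. It has a basis of Schubert classes $\sigma_w$, $w\in\MW$, of degree $\ell(w)$, and $\mu\in\ft$ defines its Lefschetz class. The second is a family of complexes of sheaves $\mO^{x,y}$, for $x,y\in\MW$, with
\[
\mO^{w,w}=R\!\Hom_{Z_M}(w\lambda,\mO^{\la})
\]
for the horizontal action of $Z_M$. For $x\le y$, embeddings of Verma modules give commuting differential operators
\[
\bar d_{x,y}:\mO^{y,v}\to\mO^{x,v},\qquad d_{x,y}:\mO^{v,y}\to\mO^{v,x}
\]
in the Hodge--Tate and in the Grothendieck--Messing direction respectively. They are normalized by the Shapovalov form (Construction \ref{con:d}).

\begin{thm}\label{thm:main}
Let $\lambda$ be $\mu$-integral, possibly singular.
\begin{enumerate}
\item $\sD_\lambda$ has an increasing filtration indexed by the lower sets of $\MW$, with $\gr_w\sD_\lambda\cong\mO^{w,w}$. The step $\Fil^i_t$ of the $t$-adic filtration corresponds to $\{w:k_w\ge i\}$.
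\item The ring $\bar C$ acts faithfully on $\sD_\lambda$, preserving this filtration, and $\mu$ acts as $\theta$. In particular
\[
\theta^{n}\ne0,\qquad\theta^{n+1}=0 .
\]
\item Let $\xi\in\bar C$ have degree $r$, and write $\xi\sigma_x=\sum_{y\ge x}c_x^y\sigma_y$. Then $\xi$ lowers the length filtration by $r$. For $\ell(y)=\ell(x)+r$, the induced map $\gr_y\to\gr_x$ is
\[
c_x^y\cdot d_{x,y}\circ\bar d_{x,y}
\]
if $x\le y$, and is zero otherwise. All the composites $d_{x,y}\circ\bar d_{x,y}$ are nonzero. In particular, whenever $y$ covers $x$, the Fontaine operator induces $d_{x,y}\circ\bar d_{x,y}$.
\item $\bar C$ is the full ring of $G\times G$-equivariant endomorphisms of the $D$-module on the local model that defines $\sD_\lambda$.
\end{enumerate}
\end{thm}

\begin{eg}
The components $\mu_\tau$ of $\mu$ in the simple factors of $\fg$ give commuting partial Fontaine operators $\theta_\tau$ with sum $\theta$. In the Hilbert case $\bar C=L[\theta_\tau]_\tau/(\theta_\tau^2)_\tau$ and $\MW$ is a cube, and for regular $\lambda$ we recover \cite[Theorem 1.3]{JVin}; see Example \ref{eg:hilbert}. In general $\bar C$ is not generated in degree one, so there are new operators. In the Siegel case of genus $g$, the $t$-adic filtration usually has $2^g$ steps, while the nilpotency order of $\theta$ is $g(g+1)/2+1$.
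\end{eg}

\begin{rmk}
If $\lambda$ comes from an algebraic representation, one can restrict to the sections that are finite under the horizontal action of $\fm$. There the Fontaine operator is a nonzero multiple of the product of the two BGG differentials of \cite{JShla}; see Proposition \ref{prop:BGG}.
\end{rmk}

Let $\fg_{\nc}$ be the sum of the simple factors of $\fg$ on which $\mu$ is nontrivial. The next result is a classicality theorem for sheaves.

\begin{thm}\label{thm:ideal}
Let $\lambda$ be $\mu$-integral, and let $I\subset U$ be a two-sided ideal containing $\ker\lambda$. Let $\sD_\lambda[I]$ be the subsheaf of the cohomology sheaf $\underline H^0(\sD_\lambda)$ killed by $I$. Then $\theta=0$ on $\sD_\lambda[I]$ if and only if $I\cap U(\fg_{\nc})$ has finite codimension in $U(\fg_{\nc})$.
\end{thm}

Finally, let $\tilde H^{i,\la}$ be the $i$-th cohomology of the complex $R\Gamma(K^p,\QQ_p)^{R\text{-}\la}$ of \cite[Theorem 4.11]{JVin}. When the group of the Shimura datum equals $G^c$, this is the space of locally analytic vectors in the $i$-th completed cohomology group.

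\begin{thm}\label{thm:global}
Let $i\ge0$.
\begin{enumerate}
\item For any $\lambda\in\ft^*$ and $a\ll0\ll b$, the ring $\bar C$ acts on the space of classes in $H^i(|\mX|,\BB_{a,b})$ that are killed by $\ker\lambda$ and by a power of $\theta$. The class $\mu$ acts as $\theta$.
\item Let $V\subset\tilde H^{i,\la}$ be a finite-dimensional $\mathrm{Gal}_L$-stable subspace, killed by a maximal ideal of the centre of $U(\mathrm{Lie}\,G^c_{\QQ_p})$. Then the Fontaine operator of $V$ satisfies $\theta^{n+1}=0$.
\end{enumerate}
\end{thm}

\begin{rmk}
Theorem \ref{thm:main} carries out, for every Shimura datum, the second of the three steps towards classicality listed in \cite[\S1.2]{JHMF}. We do not prove classicality of de Rham Hecke eigenclasses in higher rank. That would also require control of the cohomology of the fibres of $d$ and $\bar d$. Also, $\theta^n\neq0$ is a statement about sheaves, and we do not claim it on cohomology.
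\end{rmk}

The calculation for $\GL_2$ in \cite{JVin} rests on the Capelli identity. Our substitute is the observation that the distributions at a boundary point of the Vinberg semigroup form an \emph{algebra}. Its modules are the graded $\fg$-modules, and $\theta$ is the central element ``$\mu$ minus the degree''. When $\lambda$ is deformed, $\theta$ becomes semisimple, and the algebra becomes a lattice in a product of endomorphism algebras of Verma modules. The monodromy operators are then read off from the poles of the inverse Shapovalov form.

The identity $N=d\circ\bar d$ was previously known for groups of type $A_1$; see \cite{Pan}, \cite{QS}, \cite{JHMF}, \cite{JVin}, and \cite{Qiu} for an explicit constant on modular curves. Several of our tools come from representation theory. The link between the Vinberg degeneration and parabolic restriction is studied in \cite{BZG}, and the link between functions on the big cell and category $\mO$ in \cite{Sty}. The action of the coinvariant algebra on category $\mO$, and its study by deformation, are due to Soergel \cite{Soe}. The filtration by supports follows the theory of moment graphs \cite{Fie}.

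\subsection{Organization of the paper}
In \S\ref{sec:lem} we gather facts on $D$-modules, Verma modules and Schubert classes. In \S\ref{sec:dist} we identify the distributions on the Vinberg semigroup. The main calculation is in \S\ref{sec:calc}, and is purely algebraic. Theorems \ref{thm:main} and \ref{thm:ideal} are deduced in \S\ref{sec:Sh}, and Theorem \ref{thm:global} in \S\ref{sec:coh}.

\subsection{Convention}
Put $h=d\mu(1)\in\fg$. Then $\fg=\bar\fn\oplus\fm\oplus\fn$, with $\ad h$ acting by $-1,0,1$. The corresponding parabolic subgroups are $P=MN$ and $\bar P=M\bar N$. We identify $Z=S^W$ and $Z_M=S^{W_M}$ so that $z$ acts by $z(\nu)$ in highest weight $\nu-\rho$. A weight $\lambda$ is antidominant if $\langle\lambda,\beta^\vee\rangle\notin\ZZ_{>0}$ for all roots $\beta>0$.

We use the antipode to make $U$ act on sheaves on the right. On functions on $G$ this action is $(f\cdot u)(g)=f(ug)$, so the matrix coefficients of a representation have the infinitesimal character of that representation. This convention only relabels $\lambda$ and $I$.

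\section{Some technical lemmas}\label{sec:lem}

\subsection{Equivariant $D$-modules}\label{ss:Dmod}
Let $H=P\times_M\bar P$ and $Y=(G\times G)/H$, with base point $y_0$. Let $\sC$ be the category of $(\fg\times\fg,H)$-modules. Its objects are the $U$-bimodules on which $\fn$ is locally nilpotent on the left, $\bar\fn$ is locally nilpotent on the right, and $\ad\fm$ integrates to $M$. Its morphisms are the bimodule maps.

Taking the fibre at $y_0$ is an equivalence from weakly $G\times G$-equivariant left $D_Y$-modules to $\sC$ \cite[\S4]{Kas}. The module of differential operators from an equivariant coherent sheaf to $\mO_Y$ corresponds to the distributions on that sheaf supported at $y_0$.

Put $\fk=\fg\times\fg$. The formal solutions at $y_0$ of $X\in\sC$ are the linear forms $\phi$ on $X$. Such a solution is \emph{convergent} if the power series $\eta\mapsto\phi(\exp(\eta)x)$, for $x\in X$, converge on a common neighbourhood of $0$ in $\fk$. It then defines a rigid analytic solution near $y_0$.

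\begin{lem}\label{lem:conv}
If $X\in\sC$ is finitely generated, its convergent solutions separate the points of $X$.
\end{lem}
\begin{proof}
We rescale a lattice, in the manner of \cite{AW}. Let $\fk_0\subset\fk$ be a Lie lattice over $\mO_L$. Let $X_0$ be the $U(\fk_0)$-module spanned by a finite set of generators of $X$, with its standard filtration $F_i$. The module $\gr X_0$ is noetherian, so its $p$-power torsion is killed by some $p^c$.

Put $X_c=\sum_kp^{ck}F_k$. It is stable under $p^c\fk_0$. Since $p^c(F_k\cap F_{k-1}[1/p])\subset F_{k-1}$, we have
\[
X_c\cap F_i[1/p]=\sum_{k\le i}p^{ck}F_k .
\]
So $X_c$ is an increasing union of saturated finitely generated $\mO_L$-submodules, and is therefore free. The coordinate functions of a basis are bounded on $X_c$, hence convergent, and they separate points.
\end{proof}

\subsection{Verma modules}\label{ss:Verma}
Let $\nu$ be a weight with values in an $L$-algebra. Let $V(\nu)$ be the Verma module of $\fm$ with highest weight $\nu-\rho$. Let $\Delta(\nu)$ be its induction from $\fp$ to $\fg$, and let $\nabla(\nu)$ be its graded coinduction from $\bar\fp$:
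\[
\Delta(\nu)=\bigoplus_i\Sym^i\bar\fn\otimes V(\nu),\qquad
\nabla(\nu)=\bigoplus_i\Hom(\Sym^i\fn,V(\nu)).
\]
Let $\Sh:\Delta(\nu)\to\nabla(\nu)$ be the $\fg$-map that is the identity on $V(\nu)$. Put
\[
\mF=U\otimes_{U(\fp)}U(\fm)\otimes_{U(\bar\fp)}U=U(\bar\fn)\otimes U(\fm)\otimes U(\fn),
\qquad \mM(\nu)=\mF\otimes_{Z_M}\nu .
\]
The bimodule $\mF$ is the fibre of $D_Y$, and $Z_M$ acts on its middle factor. Sending the generator to $\nabla(\nu)\twoheadrightarrow V(\nu)\hookrightarrow\Delta(\nu)$ defines a bimodule map
\begin{equation}\label{eq:MtoHom}
\mM(\nu)\to\Hom(\nabla(\nu),\Delta(\nu)).
\end{equation}
For $X',X$ in category $\mO$, let $\mL(X',X)$ be the bimodule of $\ad\fm$-finite linear maps $X'\to X$ that kill all but finitely many eigenspaces of $h$.

We use the following classical results.
\begin{enumerate}
\item[(V1)] $U(\fm)$ is free over $Z_M$, and $Z_M$ is free over $Z$. Over a field, $\gr(U(\fm)\otimes_{Z_M}\nu)$ is the coordinate ring of the nilpotent cone of $\fm$, which is a domain \cite{Kos}.
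\item[(V2)] Over a field, $U(\fm)\otimes_{Z_M}\nu$ maps isomorphically onto the $\ad\fm$-finite endomorphisms of $V(\nu)$ (\cite[8.4.3]{Dix}, \cite[Corollary 6.4]{Jos}). Hence \eqref{eq:MtoHom} identifies $\mM(\nu)$ with $\mL(\nabla(\nu),\Delta(\nu))$.
\end{enumerate}

For the rest of this subsection let $\lambda$ be $\mu$-integral. Then $\lambda$ is integral on $\fg_{\nc}$. Indeed, for a root $\gamma$ of $\fg_{\nc}$ there is $v\in W$ with $\langle v\gamma,\mu\rangle=1$, and $\langle\lambda,\gamma^\vee\rangle=\langle v\lambda-vs_\gamma\lambda,\mu\rangle$.

For $w\in\MW$ write $\Delta_w,\nabla_w,\mM_w$ for the modules attached to $w\lambda$. The weight $w\lambda$ is antidominant for $\fm$, so $V(w\lambda)$ is simple. Thus $\nabla_w$ is the dual Verma module and $\Sh$ is the Shapovalov map. The same holds for deformations of $w\lambda$ over local rings. The set $\Inv(w)=\{\beta>0:w^{-1}\beta<0\}$ is the disjoint union of
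\[
\Inv^+(w)=\{\beta>0:\langle w\lambda,\beta^\vee\rangle\in\ZZ_{>0}\},\qquad
\Inv^0(w)=\{\beta\in\Inv(w):\langle w\lambda,\beta^\vee\rangle=0\}.
\]
We also use the following facts from \cite[Chapters 4 and 5]{Hum}.
\begin{enumerate}
\item[(V3)] $\Delta_e$ is simple. For $v$ in the Weyl group of $\fg_{\nc}$, it is the socle of $\Delta(v\lambda)$ and occurs there with multiplicity one. For $x\le y$ in $\MW$ there is an embedding $\Delta_x\hookrightarrow\Delta_y$, unique up to a scalar.
\item[(V4)] The Jantzen filtration satisfies $\sum_{i>0}[\Delta_w^i]=\sum_{\beta\in\Inv^+(w)}[\Delta(s_\beta w\lambda)]$.
\end{enumerate}

\begin{lem}\label{lem:crit}
\begin{enumerate}
\item A nonzero morphism from $\mM_x$ to a finite iterated extension of modules $\mM_w$ is injective.
\item $\Hom_\fg(\nabla_w,\Delta_w)$ is spanned by a composite $\nabla_w\twoheadrightarrow\Delta_e\hookrightarrow\Delta_w$.
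\end{enumerate}
\end{lem}
\begin{proof}
(1) By (V1), the associated graded of the cyclic $U(\fk)$-module $\mM_w$ is a domain, whose dimension $D$ does not depend on $w$. So every nonzero submodule of $\mM_w$ has Gelfand--Kirillov dimension $D$, and every proper quotient has smaller dimension. The image of a nonzero morphism as in (1) has dimension $D$, so the kernel is zero.

(2) By (V3) and duality, a nonzero image has head $\Delta_e$ and socle $\Delta_e$. It contains $\Delta_e$ only once, so it equals $\Delta_e$.
\end{proof}

\subsection{Schubert classes}\label{ss:Schubert}
Let $\epsilon$ be the tautological $S$-valued point of $\ft^*$. The ring $S^{W_M}\otimes_{S^W}S$ is the torus-equivariant cohomology of the flag variety of the dual group attached to $\mu$. It embeds in $\prod_{v\in\MW}S$ by $(f\otimes r)(v)=f(v\epsilon)r$. It has an $S$-basis of homogeneous elements $\sigma_w$ of degree $\ell(w)$ with
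\begin{equation}\label{eq:Schubert}
\sigma_w(v)=0\ \text{ unless }v\ge w,\qquad
\sigma_w(w)=\prod_{\beta\in\Inv(w)}\langle w\epsilon,\beta^\vee\rangle .
\end{equation}
Their images form the Schubert basis of $\bar C$. Since $\mu$ is minuscule, Chevalley's formula in $\bar C$ reads
\begin{equation}\label{eq:Chevalley}
\mu\,\sigma_x=\sum_{y\text{ covers }x}\sigma_y .
\end{equation}
See \cite[Chapter XI]{Kum}. The longest element of $\MW$ has length $n$, so $\mu^n\ne0=\mu^{n+1}$ in $\bar C$.

Let $R$ be the local ring of $\ft^*$ at $0$, with maximal ideal $\fr$ and fraction field $Q$. Put $C=S^{W_M}\otimes_{S^W}R$, so that $C/\fr C=\bar C$.

\begin{lem}\label{lem:height}
If $x,y\in\MW$ are incomparable, the ideal $\fa_{x,y}=(c(x)-c(y):c\in C)$ of $R$ has height at least two.
\end{lem}
\begin{proof}
Its zero locus is $\{x\epsilon\in W_My\epsilon\}$, which is the union of the fixed spaces of the elements $x^{-1}uy$ with $u\in W_M$. If one of these spaces is a hyperplane, then $x$ and $uy$ differ by a reflection, so they are comparable. The projection $W\to\MW$ preserves the Bruhat order, so $x$ and $y$ would be comparable too.
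\end{proof}

\section{Distributions on Vinberg semigroups}\label{sec:dist}

Let $t:\mV\to\mathbb A^1$ be the smooth family $\mathrm{Vin}^*_{G,\mu}$ of \cite[Definition 3.3]{JVin}. Over $\GG_m$ it is $G\times\GG_m$, where $(g,t)$ acts on the irreducible representation of highest weight $\nu$ by $t^{\langle\nu,\mu\rangle}g$. The group $G\times G$ acts on the first factor, and the vector field $\theta_\mu$ of loc.\ cit.\ is $t\partial_t$. By \cite[Lemma 3.4]{JVin} and its proof, the section $t\mapsto(\mu(t)^{-1},t)$ extends over $0$, and the special fibre is $Y$, with $y_0$ the value of the section.

\begin{dfn}
Let $E=\bigoplus_{j\in\ZZ}U1_j$ be the algebra in which the $1_j$ are orthogonal idempotents and
\[
u1_j=1_{j+i}u\qquad\text{for }u\in U\text{ with }[h,u]=iu .
\]
Let $\theta$ be the endomorphism $u1_j\mapsto u(h-j)1_j$ of $E$.
\end{dfn}

A $\ZZ$-graded $\fg$-module is an $E$-module, with $1_j$ the projection onto degree $j$. The operator $\theta$ commutes with left and right multiplication. By the Poincar\'e--Birkhoff--Witt theorem,
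\begin{equation}\label{eq:PBW}
E=\bigoplus_jU(\bar\fn)U(\fm)\,1_j\,U(\fn).
\end{equation}
Let $E^{\ge j}$ be the sum of the terms of index at least $j$. Since $\fn1_j=1_{j+1}\fn$ and $1_j\bar\fn=\bar\fn1_{j+1}$, it is a two-sided ideal, and $\gr^jE=E^{\ge j}/E^{>j}$ is isomorphic to $\mF$. On $\gr^jE$, the centre $Z$ acts through $Z\subset Z_M$, and $\theta$ acts as $h-j\in Z_M$. For $a<b$ put
\[
E_{a,b}=E^{>-b}/E^{>-a}.
\]
This is a finitely generated object of $\sC$, and it is free over $Z$.

\begin{prop}\label{prop:dist}
The module of differential operators from $t^a\mO_\mV/t^b\mO_\mV$ to $\mO_Y$ has fibre $E_{a,b}$ at $y_0$, compatibly in $a$ and $b$. The transpose of $\theta_\mu$ is $\theta$. For $u\in U$, the transpose of $f\mapsto f\cdot u$ is left multiplication by $u$.
\end{prop}
\begin{proof}
Let $f(g,t)$ be a section of $\mO_\mV[1/t]$ near $y_0$. Define
\[
\langle u1_ju',f\rangle=\text{the coefficient of }t^{-j}\text{ in }f(u\,\mu(t)^{-1}u',t),
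\]
where $u,u'\in U$ indicate differentiation on the left and on the right. If $[h,u]=iu$, then $\mu(t)^{-1}u=t^{-i}u\,\mu(t)^{-1}$. So the pairing is well defined on $E$, and it is compatible with both actions of $U$.

The map $\bar N\times M\times N\times\mathbb A^1\to\mV$ extending
\[
(\bar g,g_0,g,t)\mapsto(\bar g\,g_0\,\mu(t)^{-1}g,\ t)
\]
is \'etale at the origin, because $\mV$ is smooth over $\mathbb A^1$ and $\bar\fp\times\fn$ is a complement to $\mathrm{Lie}\,H$ in $\fk$. In this chart, the $j$-th summand of \eqref{eq:PBW} extracts the Taylor coefficients of the coefficient of $t^{-j}$. So the summands with $a\le-j<b$ give exactly the distributions on $t^a\mO_\mV/t^b\mO_\mV$ supported at $y_0$.

Finally,
\[
t\frac{d}{dt}\bigl(f(u\mu(t)^{-1},t)\bigr)=(\theta_\mu f)(u\mu(t)^{-1},t)-f(uh\,\mu(t)^{-1},t).
\]
The coefficient of $t^{-j}$ gives $\langle u1_j,\theta_\mu f\rangle=\langle u(h-j)1_j,f\rangle$.
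\end{proof}

\section{Fontaine operators on the local model}\label{sec:calc}

\subsection{The action of the cohomology ring}\label{ss:action}
In this subsection $\lambda\in\ft^*$ is arbitrary. Put $\tl=\lambda+\epsilon$, and make $R$ a flat $Z$-algebra by evaluation at $\tl$. For $w\in\MW$ put
\[
j_w=-k_w,\qquad\theta_w=\langle w\epsilon,\mu\rangle\in\fr .
\]
The $\theta_w$ are distinct, since $W_M$ is the stabilizer of $\mu$. Let $W(\lambda)=\{w\in\MW:j_w\in\ZZ\}$, and fix $a<b$ with $a\le k_w<b$ for all $w\in W(\lambda)$.

Evaluation at the points $w\tl$ embeds $C'=Z_M\otimes_ZR$ in $\prod_wR$, and this is an isomorphism over $Q$. The element $h$ has components $j_w+\theta_w$. So $C'=\prod_jC'_j$, where $C'_j$ is supported on $\{w:j_w=j\}$.

Every element of $(E/E^{>-a})\otimes_ZR$ is killed by a product of factors $\theta-r$ with $r\in R$. By the Chinese remainder theorem, this algebra is a direct sum of two-sided ideals, indexed by the class of $r$ modulo $\fr$.

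\begin{dfn}
Let $A$ be the summand belonging to $r\in\fr$, and put $\bar A=A/\fr A$. We still write $1_j$ for the component of $1_j$ in $A$ or in $\bar A$.
\end{dfn}

The induced filtration $A^{\ge j}$ has graded pieces
\begin{equation}\label{eq:grA}
\gr^jA=\mF\otimes_{Z_M}C'_j .
\end{equation}
They are free over $R$, and they vanish unless $j=j_w$ for some $w\in W(\lambda)$. Hence $A$ is $R$-free and is a direct summand of $E_{a,b}\otimes_ZR$. Its reduction $\bar A$ is the generalized kernel of $\theta$ on $E_{a,b}\otimes_Z\lambda$.

For $w\in W(\lambda)$, grade $\Delta(w\tl)$ so that $V(w\tl)$ has degree $j_w$. Then $\theta$ acts on it by $\theta_w$, so it is an $A$-module.

\begin{lem}\label{lem:generic}
There is an isomorphism of bimodules
\[
A\otimes_RQ\cong\bigoplus_{w\in W(\lambda)}\mM(w\tl)_Q,\qquad m\mapsto(m(w))_w,
\]
under which $\theta$ acts on the $w$-th summand by $\theta_w$. An element $m$ acts on $\Delta(w\tl)_Q$ as $m(w)\circ\Sh$. In particular $A\otimes_RQ$ acts faithfully on $\bigoplus_w\Delta(w\tl)_Q$.
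\end{lem}
\begin{proof}
By \eqref{eq:grA}, $\theta$ is semisimple on $\gr^jA\otimes Q$, with eigenvalues $\theta_w$ for $j_w=j$. No eigenvalue occurs in two graded pieces. So $\theta$ is semisimple on $A\otimes Q$, and its $\theta_w$-eigenspace lies in $A^{\ge j_w}\otimes Q$ and maps isomorphically onto the summand $\mM(w\tl)_Q$ of $\gr^{j_w}A\otimes Q$.

The other eigenspaces kill $\Delta(w\tl)_Q$, and so does $A^{>j_w}$. The idempotent $1_{j_w}$ acts as the projection onto $V(w\tl)$. This gives the formula for the action. The weight $w\tl$ is generic over $Q$, so $\Sh$ is an isomorphism there, and faithfulness follows from (V2).
\end{proof}

Let $c\in C$ act on the $w$-th summand by the scalar $c(w)$. Then $\mu\in C$ acts as $\theta$.

\begin{prop}\label{prop:C}
The lattice $A$ is stable under $C$. Hence $\bar C$ acts on $\bar A$ by bimodule endomorphisms, with $\mu$ acting as $\theta$.
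\end{prop}
\begin{proof}
Let $f\in S^{W_M}$ and $j\in\ZZ$. Since $A=\sum_j1_jA$, it suffices to show that $f\cdot1_j\in A$.

The degree $j$ part of $\Delta(w\tl)_Q$ is $\Sym^{j_w-j}\bar\fn\otimes V(w\tl)_Q$. As the weight is generic, this is a direct sum of modules $V(\nu+w\epsilon)_Q$ with $\nu\in\ft^*$. Let $\Xi\subset\ft^*$ be a finite $W_M$-stable set containing all the $\nu$ that occur, for all $w\in W(\lambda)$.

For $\nu\in\Xi$, let $\fa_\nu\subset S\otimes_LR$ be the ideal of functions vanishing at all the $R$-points $\nu+v\epsilon$, $v\in W$. These points all reduce to $\nu$, so the ideals $\fa_\nu$ are pairwise comaximal. Choose $z\in S\otimes_LR$ congruent to the translate $f(\,\cdot-\nu)$ modulo $\fa_\nu$ for every $\nu$. Then
\[
z(\nu+v\epsilon)=f(v\epsilon)\qquad(\nu\in\Xi,\ v\in W).
\]
Since $f$ is $W_M$-invariant, averaging $z$ over $W_M$ preserves these equations. So we may take $z\in Z_M\otimes_LR$. Now $z1_j\in A$ and $f\cdot1_j$ act in the same way on every $\Delta(w\tl)_Q$. They are equal by Lemma \ref{lem:generic}.
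\end{proof}

\subsection{The Bruhat filtration}
For the rest of \S\ref{sec:calc}, let $\lambda$ be $\mu$-integral, so that $W(\lambda)=\MW$. For an upper set $J\subset\MW$ put
\[
A_J=\{m\in A:m(w)=0\text{ for all }w\notin J\}.
\]
This is a $C$-stable sub-bimodule. Since $A/A^{\ge j}$ is free over $R$, we have
\begin{equation}\label{eq:tfil}
A^{\ge j}=A_{\{w:\,j_w\ge j\}} .
\end{equation}
Write $\sigma_w(w)=\delta_w\pi_w$, where
\[
\delta_w=\prod_{\beta\in\Inv^0(w)}\langle w\epsilon,\beta^\vee\rangle,\qquad
\pi_w=\prod_{\beta\in\Inv^+(w)}\langle w\epsilon,\beta^\vee\rangle .
\]
If $\lambda$ is regular, then $\delta_w=1$.

\begin{prop}\label{prop:Bruhat}
If $w$ is a minimal element of $J$, the image of $A_J$ under $m\mapsto m(w)$ is $\delta_w\mM(w\tl)$.
\end{prop}
\begin{proof}
For a total order $\prec$ refining the Bruhat order, let $\Lambda_w^\prec$ be the image in question for $J=\{v:v\succeq w\}$. Every pair $(J,w)$ arises from such an order.

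If $x\le y$, then $\Delta_x\subset\Delta_y$, so $j_x\le j_y$. We may therefore start with an order along which $j_w$ is nondecreasing. By \eqref{eq:tfil} and \eqref{eq:grA}, $\Lambda^\prec_w$ is the image of the part of $\mF\otimes_{Z_M}C'_{j_w}$ supported on $\{v\succeq w\}$. Since $\mF$ is free over $Z_M$, it is enough to find the values at $w$ of the elements of $C'$ supported on $\{v\succeq w\}$. Substituting $\tl$ for $\epsilon$ in \eqref{eq:Schubert} gives a triangular $R$-basis of $C'$. Its diagonal entry at $w$ is
\[
\prod_{\beta\in\Inv(w)}\langle w\tl,\beta^\vee\rangle\in\delta_wR^\times .
\]
This proves the claim for our first order.

Any two refinements of the Bruhat order are connected by swaps of adjacent incomparable elements. Suppose that the claim holds for $\prec$, and let $x\prec y$ be adjacent and incomparable. Let $X$ be the image of $A_{\{v\succeq x\}}$ in $\mM(x\tl)_Q\oplus\mM(y\tl)_Q$. It is an extension of $\Lambda^\prec_x$ by $\Lambda^\prec_y$, so it is $R$-free.

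Let $e_x$ be the projection onto the first summand. For $c\in C$, the element $c-c(y)$ acts on $X$ as $(c(x)-c(y))e_x$. Thus $\fa_{x,y}\,e_xX\subset X$. As $R$ is normal and $X$ is free, Lemma \ref{lem:height} gives $e_xX\subset X$. So $X=\Lambda^\prec_x\oplus\Lambda^\prec_y$, and the swap changes none of the lattices.
\end{proof}

It follows by induction that $A_J$ and $A/A_J$ are $R$-free, and that $A_{J\cup J'}=A_J+A_{J'}$. Hence the submodules $\bar A_J=A_J/\fr A_J$ of $\bar A$ form a filtration that takes unions to sums and intersections to intersections. For $w$ minimal in $J$, the map $m\mapsto\delta_w^{-1}m(w)$ gives
\begin{equation}\label{eq:grw}
\bar A_J/\bar A_{J\setminus\{w\}}\cong\mM_w .
\end{equation}
Put $\bar A_{[i]}=\bar A_{\{w:\,\ell(w)\ge i\}}$. Then $\bar A_{[i]}/\bar A_{[i+1]}=\bigoplus_{\ell(w)=i}\mM_w$.

\subsection{Monodromy operators}

\begin{lem}\label{lem:kappa}
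The map $\pi_w\Sh^{-1}$ sends $\nabla(w\tl)$ into $\Delta(w\tl)$, and its reduction $\kappa_w:\nabla_w\to\Delta_w$ is nonzero. The element $\sigma_w1_j$ lies in $\bar A_{\{v\ge w\}}$, and its image in $\mM_w$ is $\kappa_w1_j$.
\end{lem}
\begin{proof}
By \eqref{eq:Schubert} and Proposition \ref{prop:C}, $\sigma_w1_j\in A_{\{v\ge w\}}$. By Lemma \ref{lem:generic}, its $w$-component is $\delta_w\pi_w\Sh^{-1}1_j$. So $\pi_w\Sh^{-1}1_j\in\mM(w\tl)$ by Proposition \ref{prop:Bruhat}. This proves everything except that $\kappa_w\ne0$.

Put $r=\#\Inv^+(w)$. On the line $w\epsilon=s\rho$, which defines the Jantzen filtration, $\pi_w$ is a nonzero multiple of $s^r$. If $\kappa_w=0$, then $s^{r-1}\Sh^{-1}$ is integral on this line, and so $\Delta_w^r=0$. But by (V3) and (V4), $\Delta_e$ occurs once in $\Delta_w$ and $r$ times in $\bigoplus_{i>0}\Delta^i_w$. So it occurs in $\Delta_w^r$, a contradiction.
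\end{proof}

\begin{construction}\label{con:d}
By Lemma \ref{lem:crit}(2), we can factor $\kappa_w=i_wp_w$, with $p_w:\nabla_w\twoheadrightarrow\Delta_e$ and $i_w:\Delta_e\hookrightarrow\Delta_w$. For $x\le y$, (V3) and duality give unique maps
\[
i_{x,y}:\Delta_x\to\Delta_y,\qquad p_{x,y}:\nabla_y\to\nabla_x,
\qquad\text{with } i_{x,y}i_x=i_y,\quad p_xp_{x,y}=p_y .
\]
Put $\mM_{x,y}=\mL(\nabla_y,\Delta_x)$ for all $x,y\in\MW$. This is an object of $\sC$, since $x\lambda-y\lambda$ lies in the root lattice, and $\mM_{w,w}=\mM_w$. Composition with $i_{x,y}$ and with $p_{x,y}$ gives commuting maps
\begin{equation}\label{eq:dd}
\mM_{x,v}\to\mM_{y,v},\qquad\mM_{v,x}\to\mM_{v,y}.
\end{equation}
Their composite
\[
N_{x,y}:\mM_x\to\mM_y,\qquad\phi\mapsto i_{x,y}\circ\phi\circ p_{x,y},
\]
is injective and independent of the chosen factorizations. It sends $\kappa_x1_j$ to $\kappa_y1_j$.
\end{construction}

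\begin{thm}\label{thm:local}
\begin{enumerate}
\item Let $\xi\in\bar C$ have degree $r$, with $\xi\sigma_x=\sum_{y\ge x}c_x^y\sigma_y$. Then $\xi\bar A_{[i]}\subset\bar A_{[i+r]}$, and the induced map on the summand $\mM_x$ of $\bar A_{[i]}/\bar A_{[i+1]}$ is $\sum_yc_x^yN_{x,y}$.
\item The map $\bar C\to\End_{\sC}(\bar A)$ is an isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
(1) We use descending induction on $i$. Suppose that $\xi\bar A_{[i+1]}\subset\bar A_{[i+r+1]}$, and let $\ell(x)=i$. Then $\xi$ induces a morphism $\mM_x\to\bar A/\bar A_{[i+r+1]}$. By Lemma \ref{lem:kappa}, it sends $\kappa_x1_j$ to the class of $\xi\sigma_x1_j$, which is $\sum_yc_x^y\kappa_y1_j$. The morphism $\sum_yc^y_xN_{x,y}$ does the same. Their difference kills $\kappa_x1_j$, which is nonzero for some $j$. So the difference is zero by Lemma \ref{lem:crit}(1).

(2) Let $\xi=\sum_wa_w\sigma_w\ne0$, and take $w$ of minimal length with $a_w\ne0$. Then $\xi1_j\in\bar A_{[\ell(w)]}$ has component $a_w\kappa_w1_j$ in $\mM_w$, which is nonzero for some $j$. So the map is injective.

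A morphism $f:\bar A\to\mM_w$ is determined by the elements $f(1_j)\in\mL(\nabla_w,\Delta_w)$. A power of $h-j$ kills $f(1_j)$ on either side, and $uf(1_j)=f(1_{j+i})u$ whenever $[h,u]=iu$. So the $f(1_j)$ are the graded components of a $\fg$-map $\nabla_w\to\Delta_w$. By Lemma \ref{lem:crit}(2), $\dim\Hom_\sC(\bar A,\mM_w)\le1$. With \eqref{eq:grw} this gives $\dim\End_\sC(\bar A)\le\#\MW=\dim\bar C$.
\end{proof}

\subsection{Comparison with BGG differentials}
In this subsection $\lambda$ is the infinitesimal character of an algebraic representation of $G$. Let $F_w$ be the irreducible representation of $M$ on which $Z_M$ acts through $w\lambda$. Put $\Delta^P_w=U\otimes_{U(\fp)}F_w$. Then $\mM_w$ has the quotient
\[
\mP_w=U(\bar\fn)\otimes\End(F_w)\otimes U(\fn)=\Delta_w^P\boxtimes(F_w^*\otimes_{U(\bar\fp)}U).
\]
The corresponding $D_Y$-module is the pullback of an external product of induced $D$-modules on the two flag varieties, as in \cite[Construction 6.1]{JVin}.

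If $y$ covers $x$, the BGG differential $\Delta_x^P\to\Delta^P_y$ is nonzero \cite{Lep}. It spans $\Hom_\fg(\Delta^P_x,\Delta^P_y)$, because the simple quotient of $\Delta^P_x$ occurs at most once in $\Delta_y^P$ when the lengths differ by one. The same holds for the right modules.

\begin{prop}\label{prop:BGG}
If $y$ covers $x$, then $N_{x,y}$ induces a map $\mP_x\to\mP_y$, which is a nonzero multiple of the external product of the two BGG differentials.
\end{prop}
\begin{proof}
Let $\psi\in\mP_y$ be the image of the generator of $\mM_x$. It is killed by $\fn$ on the left and by $\bar\fn$ on the right. It commutes with $\fm$, and $Z_M$ acts on it through $x\lambda$. So $\psi$ is a multiple of the identity element of $F_x\otimes F_x^*$, embedded in $\mP_y$ by the BGG differentials. It remains to show that $\psi\ne0$.

Let $\zeta$ be the sum of the roots in $\fn$, and specialize $R\to L[s]_{(s)}$ by $y\epsilon=s\zeta$. Both $\zeta$ and $\mu$ are dominant with stabilizer $W_M$. So for $v\ne y$, the element $\theta_y-\theta_v$ becomes a nonzero multiple of $s$. Let $X$ and $X'$ be the induction and the graded coinduction of the twist of $F_y$ by $s\zeta$, with the natural map $\Sh:X\to X'$. Then $X$ is an $A$-module on which $\theta=\theta_y$.

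An element $m\in A$ with $m(y)\in\mM(y\tl)$ acts on $X$ as $m(y)\circ\Sh$. To see this, we may multiply $m$ by $\prod_{v\ne y}(\theta-\theta_v)$, which acts on $X$ by a nonzero scalar. Then $m$ is supported at $y$ and lies in $A^{\ge j_y}$, and the formula follows as in Lemma \ref{lem:generic}.

Choose $m\in A_{\{v\ge x\}}$ such that $m(x)$ is the generator, and put $m'=(\theta-\theta_x)m\in A_{\{v>x\}}$. By Theorem \ref{thm:local} and \eqref{eq:Chevalley}, the element $m'(y)\in\mM(y\tl)$ defines a map $X'\to X$ that reduces to $\psi$. On $X$ we have
\[
(\theta_y-\theta_x)\,m=m'(y)\circ\Sh .
\]
If $\psi=0$, we may divide this identity by $s$. Then $m$ kills the kernel of $\Sh$ on $\Delta^P_y=X/sX$. This kernel is the maximal proper submodule, so it contains the image of $\Delta^P_x$. But $m$ acts as the identity on $F_x\subset\Delta_x^P$, and $F_x$ injects into $\Delta^P_y$. This is a contradiction.
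\end{proof}

\begin{eg}\label{eg:hilbert}
In the Hilbert case $M=T$, so $\mM_w=\mP_w$. Let $e,f$ be the root vectors of a standard $\mathfrak{sl}_2$-triple in the factor $\tau$, with root $\alpha$. Put $r=-\langle\lambda,\alpha^\vee\rangle\ge1$; this is $k_\tau-1$ in the notation of \cite{JVin}. For $\mathfrak{sl}_2$, the element $e^rf^r$ acts on the highest weight vector of $\Delta(s_\alpha\tl)$ by $r!\,(r-1)!\,\pi_{s_\alpha}$ modulo $\fr^2$. Hence on this factor the monodromy operator is
\[
1\longmapsto\frac{f^r\otimes1\otimes e^r}{r!\,(r-1)!}.
\]
In weight one, where $r=0$, Construction \ref{con:d} gives the identity map.

For any Shimura datum, $\mu_\tau\in C$ acts by a scalar in $\fr$ on the subquotient of $A$ where the $\tau$-component of $w$ is fixed. So $\theta_\tau$ vanishes on the corresponding subquotient of $\bar A$, as in \cite[Theorem 1.3(3)]{JVin}.
\end{eg}

\subsection{Quotients by ideals}

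\begin{prop}\label{prop:ideal}
Let $I\subset U$ be a two-sided ideal containing $\ker\lambda$. Then $\theta=0$ on $\bar A/I\bar A$ if and only if $I\cap U(\fg_{\nc})$ has finite codimension in $U(\fg_{\nc})$.
\end{prop}
\begin{proof}
We may extend scalars to an algebraic closure of $L$. The operator $\theta$ is the nilpotent part of left multiplication by $h$, and $h$ is the sum of a central element and a semisimple element of $\fg_{\nc}$. If $U(\fg_{\nc})$ acts through a finite-dimensional quotient, then $h$ acts semisimply, and $\theta=0$.

Now suppose that the codimension is infinite. Call a simple root $\gamma$ of $\fg_{\nc}$ \emph{free} if some simple highest weight module killed by $I$ is not locally finite for the copy of $\mathfrak{sl}_2$ attached to $\gamma$.

\emph{Step 1: there is a free root.} The ideal $I$ contains a finite product of prime ideals containing $I$. Each of them is the annihilator of a simple highest weight module (\cite[\S8.5]{Dix}, \cite{Duf}). If no root were free, each would meet $U(\fg_{\nc})$ in an ideal of finite codimension. So would their product, and hence so would $I$.

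\emph{Step 2: a module attached to a free root.} Let $\gamma$ be free, with $\mathfrak{sl}_2$-triple $(e,\gamma^\vee,f)$. Let $X_0$ be a module as in the definition, with highest weight vector $v$ of weight $\nu$. Then $f$ is injective on $X_0$, and $\langle\nu,\gamma^\vee\rangle=-1-r$ for an integer $r\ge0$. We use Mathieu's twisted localization \cite[Lemma 4.3]{Mat}. The formula
\[
u\mapsto f^{-s}uf^s=\sum_{i\ge0}\binom{-s}{i}(\ad f)^i(u)f^{-i}
\]
defines a homomorphism $U\to U[f^{-1}][s]$. Twisting by it gives a $U$-module
\[
f^sX_0[f^{-1}]\otimes L[s]/(s^2),
\]
which is again killed by $I$. On the vector $x=f^sv$, the algebra $\ft$ acts through $\nu-s\gamma$. The root vectors of the other simple roots kill every $f^{s-i}v$, and
\[
e^{r+1}x=\pm\prod_{i=0}^r(s-i)(s+r-i)\cdot f^{s-r-1}v=0,
\]
because the product is divisible by $s^2$. So $x$ is $\fb$-finite. The module $X=U[s]\,x$ therefore has finite length, and its simple subquotients are highest weight modules killed by $I$. An element of $\ft$ on which $\gamma$ is nonzero does not act semisimply on $X$.

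\emph{Step 3: conclusion.} Let $\gamma'$ be adjacent to $\gamma$ in the Dynkin diagram. Its coroot is not semisimple on $X$, so $X$ is not locally finite for the corresponding $\mathfrak{sl}_2$. The same is then true of one of its simple subquotients, and so $\gamma'$ is free. Hence all simple roots of some simple factor of $\fg_{\nc}$ are free, and we may choose $\gamma$ with $\langle\gamma,\mu\rangle=1$.

Grade $X$ by the generalized eigenvalues of $h$, which are integers bounded above by $\max_wj_w$. Then $X$ is an $\bar A$-module killed by $I\bar A$, and $\theta x=-sx\ne0$. So $\theta\ne0$ on $\bar A/I\bar A$.
\end{proof}

\section{Fontaine operators on Shimura varieties}\label{sec:Sh}

We recall the geometric input. By \cite[Theorem 1.6]{JVin}, there is a stack $\bar\mX$ over $|\mX|$ with a map $\bar\pi:\bar\mX\to Y^{\mathrm{alg.dR}}/G$ over $L_\infty$. Here the quotient is by the second factor of $G\times G$. The pullback along $\bar\pi$ of the formal completion of $\mV$ along $Y$, taken modulo $G$, is the thickening with structure sheaf $\BB^+$.

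For $X\in\sC$, regard the associated $D_Y$-module as a sheaf on $Y^{\mathrm{alg.dR}}/G$. Let $\Phi(X)$ be the pushforward to $|\mX|$ of
\[
\underline{R\!\Hom}(\bar\pi^*X,\mO_{\bar\mX}).
\]
The functor $\Phi$ is contravariant, and takes short exact sequences to fibre sequences. By \cite[Lemma 2.11, Corollaries 4.15 and 4.17]{JVin}, $\BB^+$ is obtained by applying $\Phi$ to the module of differential operators from $\mO_\mV$ to $\mO_Y$. This identification respects the filtrations and the action of $\fg$, and it matches $\theta$ with $\theta_\mu$. After truncating and twisting by $t^a$, Proposition \ref{prop:dist} gives
\begin{equation}\label{eq:BPhi}
\BB_{a,b}\cong\Phi(E_{a,b}),
\end{equation}
compatibly with the filtrations, with $Z$ and with $\theta$. In particular $\Phi(\mF)=\mO^{\la}$.

Concretely, a finitely generated $X\in\sC$ has a resolution by modules $U(\fk)\otimes_{U(\mathrm{Lie}\,H)}V_i$, with $V_i$ finite-dimensional representations of $H$. This is a complex of equivariant vector bundles and differential operators on $Y$. By smooth base change, $\Phi(X)$ is the induced complex of vector bundles over $\mO^{\la}$. So $\Phi(X)$ lies in nonnegative degrees, and $\underline H^0\Phi(X)$ is the sheaf of solutions of $X$ with coefficients in $\mO^{\la}$. We do not need the higher cohomology sheaves to vanish.

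\begin{lem}\label{lem:faithful}
The functor $\underline H^0\Phi$ is faithful on finitely generated objects of $\sC$.
\end{lem}
\begin{proof}
Let $f:X\to X'$ be nonzero. By the description above, we may test the nonvanishing of $\underline H^0\Phi(f)$ after the flat base change from $L_\infty$ to $\CC_p$. By Lemma \ref{lem:conv}, $X'$ has a rigid analytic solution $\phi$ near $y_0$ such that $\phi\circ f$ does not vanish at $y_0$. By equivariance, the same holds at every point of $Y(\CC_p)$.

Choose a $\CC_p$-point $x$ of the open Shimura variety at infinite level. The de Rham torsor with its flat connection is trivial on a small polydisc around the image of $x$ at finite level. Over this polydisc, the period map lifts to a map to the rigid variety $Y^{\mathrm{an}}$. Pullback along this map commutes with differential operators, by the Cartesian square of \cite[\S1.3]{JShla}, which is the special fibre of the one above. Take a solution $\phi$ as above at the image of $x$. Its pullback is a section of $\underline H^0\Phi(X')$ near $x$ whose image in $\underline H^0\Phi(X)$ does not vanish at $x$.
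\end{proof}

\begin{dfn}
For $\mu$-integral $\lambda$, put $\mO^{x,y}=\Phi(\mM_{x,y})$. Let $\bar d_{x,y}$ and $d_{x,y}$ be the images under $\Phi$ of the first and the second map in \eqref{eq:dd}.
\end{dfn}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $E_{a,b}$ is free over $Z$, \eqref{eq:BPhi} gives $R\!\Hom_Z(\lambda,\BB_{a,b})\cong\Phi(E_{a,b}\otimes_Z\lambda)$. The module $E_{a,b}\otimes_Z\lambda$ is the direct sum of $\bar A$, where $\theta$ is nilpotent, and a summand where $\theta$ is invertible. Hence
\[
\sD_\lambda\cong\Phi(\bar A).
\]
In the same way $\Phi(\mM_w)\cong R\!\Hom_{Z_M}(w\lambda,\mO^{\la})$, since $\mF$ is free over $Z_M$.

To the lower set with complement $J$ we attach $\Phi(\bar A/\bar A_J)$. Then (1) follows from \eqref{eq:grw} and \eqref{eq:tfil}. Part (4) is Theorem \ref{thm:local}(2). Part (2) follows from it together with Proposition \ref{prop:C}, Lemma \ref{lem:faithful} and \S\ref{ss:Schubert}. Part (3) follows from Theorem \ref{thm:local}(1) and \eqref{eq:Chevalley}, because $\Phi(N_{x,y})=d_{x,y}\circ\bar d_{x,y}$. This composite is nonzero by Lemma \ref{lem:faithful}.
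\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ideal}]
The operators $f\mapsto f\cdot u$, for $u\in I$, act on the $D_Y$-module attached to $\bar A$. Since $I$ is stable under the adjoint action, the sum of their images is an equivariant submodule. Its fibre at $y_0$ is $I\bar A$, by Proposition \ref{prop:dist}. As $\underline H^0\Phi$ takes cokernels to kernels, we get $\sD_\lambda[I]=\underline H^0\Phi(\bar A/I\bar A)$. Now apply Proposition \ref{prop:ideal} and Lemma \ref{lem:faithful}.
\end{proof}

\section{Fontaine operators on completed cohomology}\label{sec:coh}

An eigenclass for $Z$ in a single cohomology group need not lift to the cohomology of $\sD_\lambda$. So Theorem \ref{thm:global} does not follow formally from Theorem \ref{thm:main}. We use instead that the action of \S\ref{ss:action} is defined over $R$.

\begin{proof}[Proof of Theorem \ref{thm:global}]
(1) Take $a,b$ as in \S\ref{ss:action}, and put $\mathcal E=\End_\sC(E_{a,b})$. The module $E_{a,b}$ is finitely presented over the noetherian ring $U\otimes_ZU^{\mathrm{op}}$, and $R$ is flat over $Z$. So $\mathcal E\otimes_ZR$ is the ring of $R$-linear bimodule endomorphisms of $E_{a,b}\otimes_ZR$.

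Extend the action of $C$ on the summand $A$ by zero, and reduce modulo $\fr$. We obtain a linear multiplicative map
\[
\bar C\to\mathcal E/(\ker\lambda)\mathcal E .
\]
It sends $1$ to an idempotent $q(\theta)$, where $q$ is a polynomial with $q(0)=1$, and it sends $\mu$ to $\theta q(\theta)$. Its image commutes with $\theta$.

By \eqref{eq:BPhi}, $\mathcal E$ acts on $H^i(|\mX|,\BB_{a,b})$. On the subspace killed by $\ker\lambda$, it acts through $\mathcal E/(\ker\lambda)\mathcal E$. On the generalized kernel of $\theta$ in that subspace, $q(\theta)$ is both idempotent and locally unipotent, so it is the identity. This proves (1).

(2) Write $B_{a,b}=t^aB_{\dR}^+/t^bB^+_{\dR}$, and let $D_{\mathrm{arith}}$ be the derived decompletion functor of \cite[Notation 4.7]{JVin}. By \cite[Theorem 4.11]{JVin},
\[
R\Gamma(|\mX|,\BB_{a,b})\cong D_{\mathrm{arith}}\bigl(R\Gamma(K^p,\QQ_p)^{R\text{-}\la}\mathbin{\hat\otimes}B_{a,b}\bigr).
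\]
By \cite[\S7]{RC}, the cohomology groups $\tilde H^{j,\la}\mathbin{\hat\otimes}\CC_p$ admit decompletions, so $D_{\mathrm{arith}}$ has no higher cohomology on them or on their Tate twists. Hence
\[
H^i(|\mX|,\BB_{a,b})\cong D_{\mathrm{arith}}(\tilde H^{i,\la}\mathbin{\hat\otimes}B_{a,b})\supset D_{\mathrm{arith}}(V\otimes B_{a,b}).
\]
For $a\ll0\ll b$, the Fontaine operator of $V$ is the action of $\theta$ on its generalized kernel in the last space. Enlarging $L$ does not change its nilpotency order. So we may assume that the given maximal ideal generates in $Z$ a finite intersection of ideals $\ker\lambda$ with $\lambda\in\ft^*$. The generalized kernel then lies in a finite direct sum of the spaces considered in (1). Since $\mu^{n+1}=0$ in $\bar C$, we conclude that $\theta^{n+1}=0$.
\end{proof}

\end{document}
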